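\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\arr}{\stackrel{r}{\rightarrow}}
\newcommand{\Blow}[2]{\mathrm{B}\big(#1 \arr #2 ; t\big)}
\newcommand{\Ram}{\mathrm{R}_r}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{The growth of blowup Ramsey numbers with many colours}
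\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H[t]$ be the $t$-blowup of a graph $H$. A random colouring shows that the
$r$-colour Ramsey number of $K_k[t]$, and its blowup Ramsey number in any host
graph, grow at least like $r^{(k-1)t/2}$. We show that, for $r \geq k^2$, this
exponent is too small by a factor of order $k$ in every host. We also prove a
matching upper bound: the Ramsey number is $r^{\Theta(k^2t)}$ for large $t$.
Next, we show that a graph $F$ of bounded chromatic number and maximum degree
$\Delta$ has $r$-colour Ramsey number at most $2^{O((r+\Delta)\log^2 r)}v(F)$.
For each fixed non-bipartite $H$, this determines the logarithm of the Ramsey
number of $H[t]$ up to a factor $O(\log^2 r)$, for all $r$ and $t$.
\end{abstract}

\maketitle

\section{Introduction}

For graphs $G$ and $H$, the notation $G \arr H$ means that some copy of $H$ is
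monochromatic whenever the edges of $G$ are coloured with $r$ colours. The Ramsey
number $\Ram(H)$ is the least $n$ with $K_n \arr H$. For $k \geq 3$ and
$r \geq 2$, the arguments of Erd\H{o}s and Szekeres~\cite{ES},
Erd\H{o}s~\cite{Erdos} and Lefmann~\cite{Lefmann} give
\begin{equation}\label{eq:classical}
  2^{\Omega(rk)} \leq \Ram(K_k) \leq r^{rk}.
\end{equation}
Complete bipartite graphs behave differently, as $\Ram(K_{t,t}) = r^{\Theta(t)}$
is polynomial in $r$ for $t \geq 2$.

Blowups lie between these two examples. The graph $H[t]$ has a class of $t$
independent vertices for each vertex of $H$, and two classes are completely joined
when the corresponding vertices are adjacent. Souza~\cite{Souza} defined the
\emph{blowup Ramsey number} $\Blow{G}{H}$ as the least $n$ such that every
$r$-colouring of $G[n]$ has a monochromatic $H[t]$ whose classes lie in the classes
of a copy of $H$ in $G$. He proved that this number is exponential in $t$ whenever
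$G \arr H$, and conjectured an upper bound that does not involve the host $G$. Fox,
Luo and Wigderson~\cite{FLW} obtained a bound $ab^t$ with $b$ independent of $G$.
Gir\~ao and Hancock~\cite{GH} showed that $a$ may have to depend on $G$.

The size of the base $b$ is poorly understood. For $H = K_k$, the lower bound
in~\cite{Souza} comes from a random colouring and has base $r^{(k-1)/2}$. In the
upper bound, it is $\log b$ that is a power of $r$, even after the recent progress
of Fox, Wigderson and Zhou~\cite{FWZ}. Gir\~ao, Hunter and Wigderson~\cite{GHW}
proved that $\Ram(H[t]) \leq r^{O_H(t)}$ if $H$ is triangle-free and
$t \geq 100^{v(H)}r^{4v(H)^2}$. They conjectured such a bound for $H=K_3$ and
large $t$.

In this paper we find the order of the exponent for cliques. It is not the one
suggested by the random colouring, whatever the host.

\begin{theorem}\label{thm:growth}
There are absolute constants $c, C > 0$ such that the following hold for all
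$k \geq 3$ and $r \geq 2$.
\begin{enumerate}
\item If $G \arr K_k$ and $t \geq 1$, then
\[
  v(G) \cdot \Blow{G}{K_k} \geq \Ram(K_k[t]) \geq (1+r/k)^{ck^2t}.
\]
\item If $G \arr K_{2k}$ and $t$ is large in terms of $G$ and $r$, then
\[
  \Blow{G}{K_k} \leq r^{Ck^2t}.
\]
\end{enumerate}
In particular, $\Ram(K_k[t]) = r^{\Theta(k^2t)}$ if $r \geq k^2$ and $t$ is large
in terms of $k$ and $r$.
\end{theorem}

For $r \leq k$, part~(i) reads $\Ram(K_k[t]) \geq 2^{\Omega(rkt)}$. So in this
range $K_k[t]$ is about as hard to find as the clique on the same $kt$ vertices,
for which \eqref{eq:classical} gives $r^{rkt}$. For all $k$ and $r$, and large $t$,
we thus know $\log \Ram(K_k[t])$ up to a factor $O(\log k)$. It is exponential
growth in $r$ that holds up to $r \approx k$, and polynomial growth of degree
about $k^2t$ that holds afterwards.

Our second result needs no assumption on $t$, and applies to all sparse graphs. Let
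$F$ be $k$-colourable with maximum degree $\Delta$. Fox and Sudakov~\cite{FS} proved
that $\Ram(F) \leq r^{O(rk\Delta)}v(F)$; see~\cite{DS} for recent work on Ramsey
numbers of sparse graphs. We show that $r$ and $\Delta$ contribute additively to
the exponent.

\begin{theorem}\label{thm:sparse}
There is an absolute constant $C$ such that, for all $k, r \geq 2$, every
$k$-colourable graph $F$ of maximum degree at most $\Delta$ satisfies
\[
  \Ram(F) \leq
  \exp\Big( C\big(rk + k^8\Delta + k^{10}\log^2 r\big)\log^2 r \Big)\, v(F).
\]
\end{theorem}

For instance, if $r \geq k^{10}$ and $t \leq r/k^8$, then
$\log \Ram(K_k[t]) = O(rk\log^2 r)$. This is within a factor $O(\log^2 r)$ of the
lower bound~\eqref{eq:classical} for $K_k$ itself. For a fixed graph we get the
following.

\begin{corollary}\label{cor:fixed}
If $H$ is not bipartite, then for all $r \geq 2$ and $t \geq 1$,
\[
  \Omega(r + t\log r) \leq \log \Ram(H[t]) \leq O_H\big((r+t)\log^2 r\big).
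\]
\end{corollary}

Both upper bounds use a version of Nikiforov's blowup theorem~\cite{Nik} with the
right dependence on the density. We state it in Section~\ref{sec:upper}, where we
deduce Theorem~\ref{thm:growth}(ii), and prove it in Appendix~\ref{sec:appendix}.
As in~\cite{FWZ}, we choose one vertex at a time while maximising an energy. To
control the loss in a step, we adapt a positivity argument of Kelley and
Meka~\cite{KM}, which was developed for graphs in~\cite{KLM,FHHK}.

In Section~\ref{sec:lower} we prove Theorem~\ref{thm:growth}(i) by overlaying
Gaussian random geometric graphs. Section~\ref{sec:sparse} contains the proof of
Theorem~\ref{thm:sparse}. Its main step is a Ramsey theorem that finds a dense
family of monochromatic cliques at almost the cost of finding a single one. In
Section~\ref{sec:open} we describe the gaps that remain. Logarithms are natural,
and we have not optimised constants.

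\section{Upper Bound}\label{sec:upper}

Let $V_1, \dots, V_h$ be non-empty sets of vertices of a graph, not necessarily
disjoint. We call a tuple in $V_1 \times \dots \times V_h$ a \emph{clique} if its
entries are pairwise adjacent. The \emph{clique density} of the sets is the
proportion of tuples that are cliques. Nikiforov~\cite{Nik} showed that positive
clique density forces a blowup of logarithmic size. We need the following form of
his theorem.

\begin{theorem}\label{thm:nik}
Let $h \geq 2$, $t \geq 1$ and $\ell \geq \log 2$. Suppose that $V_1, \dots, V_h$
each have at least $n$ vertices, and have clique density at least $e^{-\ell}$.
\begin{enumerate}
\item If $\log n \geq 3000h^5\ell(t+\ell)$, then there is a copy of $K_h[t]$ with
its $i$th class in $V_i$ for every $i$.
\item If $h = 2k$, $t$ is large in terms of $k$ and $\ell$, and
$\log n \geq 5000\,\ell t$, then there is a copy of $K_k[t]$ with its classes in
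$k$ different sets $V_i$.
\end{enumerate}
\end{theorem}

For fixed $h$ and $t \geq \ell$, part~(i) gives $t$ of order $(\log n)/\ell$. This
is the optimal order, proved in~\cite{GHW} for triangle-free graphs and conjectured
there in general. The point of~(ii) is that its constant does not depend on $k$.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that the following hold when $t$ is large in
terms of $G$ and $r \geq 2$.
\begin{enumerate}
\item If $G \arr K_{2k}$, then $\Blow{G}{K_k} \leq r^{Ck^2t}$.
\item If $H$ has an edge and $G \arr H$, then
$\Blow{G}{H} \leq r^{Cv(H)^5e(H)t}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We reduce to Theorem~\ref{thm:nik} as in~\cite{FLW}. The multicolour form of the
regularity lemma of Duke, Lefmann and R\"odl (see~\cite[Lemma~1]{FLW}) says the
following. For every $\eta > 0$ there is $\beta = \beta(\eta, v(G)) > 0$ such that,
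in any $r$-colouring of $G[n]$, the vertex classes have subsets $W_u$ of size at
least $\beta n$ with $(W_u, W_v)$ $\eta$-regular in every colour, for each edge
$uv$ of $G$.

Suppose that $G \arr H$, and take $\eta = r^{-e(H)}/(2e(H))$. Give each edge $uv$ of
$G$ a most frequent colour between $W_u$ and $W_v$. We obtain a monochromatic copy
of $H$ in $G$, say in red. By the counting lemma, the proportion of tuples in the
corresponding sets $W_u$ that form a red $H$ is at least
$r^{-e(H)} - e(H)\eta \geq r^{-2e(H)}$.

For~(i), take $H = K_{2k}$ and apply Theorem~\ref{thm:nik}(ii) to the red graph
with $\ell = 4k^2\log r$. For~(ii), join $W_u$ and $W_v$ completely when $uv$ is a
non-edge of the copy of $H$, and apply Theorem~\ref{thm:nik}(i) with
$\ell = 2e(H)\log r$. In both cases the factor $\beta$ is absorbed once $t$ is
large.
\end{proof}

Part~(i) is Theorem~\ref{thm:growth}(ii). Taking $G$ to be a large complete graph
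gives $\Ram(K_k[t]) \leq r^{O(k^2t)}$ for large $t$.

\section{Lower Bound}\label{sec:lower}

The first inequality in Theorem~\ref{thm:growth}(i) holds because $G[n]$ has
$v(G)n$ vertices. This section is devoted to the second.

\begin{theorem}\label{thm:lower}
There is $c > 0$ such that $\Ram(K_k[t]) \geq (1+r/k)^{ck^2t}$ for all $k \geq 3$,
$r \geq 2$ and $t \geq 1$.
\end{theorem}

Random geometric graphs were introduced to this kind of problem by Ma, Shen and
Xie~\cite{MSX}, and their Gaussian form is due to Hunter, Milojevi\'c and
Sudakov~\cite{HMS}. We overlay independent copies and give the remaining pairs one
last colour, as Sawin~\cite{Sawin} did. This combination was used for cliques
in~\cite{CP,ALM}, where it improves the constant in the exponent. Our gain of an
unbounded factor comes from a different effect. In the dimension we choose, all
edges of $K_k[t]$ can have a markedly negative inner product only if the sums of
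the vectors in the classes are abnormally long.

We use two standard estimates. If $Z$ is a standard Gaussian vector in
$\mathbb{R}^m$, then Chernoff's bound gives
\begin{equation}\label{eq:chi}
  \Prob\big(|Z|^2 \geq 4m\big) \leq e^{-m/2}.
\end{equation}
If $X$ is an $n \times d$ matrix of independent standard Gaussians and $n \leq d$,
then with probability at least $1 - 2e^{-u^2/2}$ its singular values all lie within
$\sqrt n + u$ of $\sqrt d$; see~\cite[Theorem~II.13]{DSz}. We also note that
\begin{equation}\label{eq:mix}
  e^{-a} + (1-e^{-a})e^{-b} \leq e^{-b/4}
  \qquad \text{if } b > 0 \text{ and } a \geq \max\{1,b\}.
\end{equation}
Indeed, the left side is at most $2e^{-b}$, which suffices for $b \geq 1$, and it
is at most $1 - (1-1/e)^2b$ for $b \leq 1$.

\begin{proposition}\label{prop:gauss}
Let $k \geq 3$, $(k-1)t \geq 512$ and $\lambda \geq 1$, and set
\[
  d = \big\lfloor (k-1)^2t^2\lambda^2/16 \big\rfloor
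  \qquad \text{and} \qquad p = e^{-100\lambda^2}.
\]
Assign independent standard Gaussian vectors in $\mathbb{R}^d$ to the vertices of
$K_k[t]$. Call an edge \emph{obtuse} if the inner product of its two vectors is at
most $-\lambda\sqrt d$. Then
\begin{enumerate}
\item all edges are obtuse with probability at most $e^{-kd/2}$;
\item no edge is obtuse with probability at most $e^{-pk^2t^2/288}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S_i$ be the sum of the vectors in the $i$th class. Since
$|S_1 + \dots + S_k|^2 \geq 0$, if all edges are obtuse then
\[
  \sum_i |S_i|^2 \geq -\sum_{i \neq j} \langle S_i, S_j \rangle
  \geq k(k-1)t^2\lambda\sqrt d \geq 4kdt.
\]
The vector $(S_1, \dots, S_k)/\sqrt t$ is standard Gaussian in $\mathbb{R}^{kd}$,
so~(i) follows from~\eqref{eq:chi}.

For~(ii), fix a copy of $K_{n,n}$ in $K_k[t]$ with $n = \lfloor k/2 \rfloor t$.
Note that $kt/3 \leq n \leq (k-1)t$ and $d \geq (k-1)^2t^2/32 \geq 16n$. Let the
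rows of $X$ be the vectors on one side. Except with probability
$2e^{-d/32} \leq e^{-d/64}$, the singular values of $X$ lie in
$[\sqrt d/2, 3\sqrt d/2]$. Fix such an $X$.

Let $y$ be a vector on the other side. The covariance matrix of $Xy/\sqrt d$ has
eigenvalues in $[1/4, 9/4]$. Hence $Xy/\sqrt d$ is distributed as $W + Z/2$, where
$Z$ is standard Gaussian in $\mathbb{R}^n$ and $W$ is an independent centred
Gaussian with covariance at most $2I$. By~\eqref{eq:chi}, we have $|W|^2 < 8n$
except with probability $e^{-n/2}$. In that case $W_i \leq 4$ for at least $n/2$
indices $i$. For each of them, $Z_i \leq -10\lambda$ implies
$W_i + Z_i/2 \leq -\lambda$, and these events are independent and have probability
at least $p$. By~\eqref{eq:mix} with $a = n/2$ and $b = pn/2$, the probability that
no edge of $K_{n,n}$ at $y$ is obtuse is at most $e^{-pn/8}$.

Given $X$, the $n$ vectors $y$ are independent. A second use of~\eqref{eq:mix},
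with $a = d/64$ and $b = pn^2/8$, bounds the probability in~(ii) by
$e^{-pn^2/32}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The edges of $K_{2^r}$ can be split into $r$ bipartite graphs, so
$\Ram(K_k[t]) > 2^r$. As $k^2t\log(1+r/k) \leq ktr$, this settles the case
$(k-1)t < 512$.

Otherwise, put $x = r/k$ and $\lambda^2 = 1 + \frac{1}{200}\log(1+x)$, and take $d$
and $p$ from Proposition~\ref{prop:gauss}. Give every vertex of $K_N$ a list of
$r-1$ standard Gaussian vectors in $\mathbb{R}^d$, all independent. An edge
receives the least colour $j \leq r-1$ for which it is obtuse with respect to the
$j$th vectors. If there is none, it receives colour $r$. The expected number of
monochromatic copies of $K_k[t]$ is at most
\begin{equation}\label{eq:first}
  N^{kt}\Big( re^{-kd/2} + e^{-(r-1)pk^2t^2/288} \Big).
\end{equation}

We have $kd/4 \geq k(k-1)^2t^2\lambda^2/128 \geq 2048k\lambda^2$ and
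$r \leq ke^{200\lambda^2}$. So the first term in the bracket is at most
$e^{-kd/4}$. For the second term, the inequality $x/\sqrt{1+x} \geq \log(1+x)$
gives
\[
  (r-1)p \geq \frac{e^{-100}kx}{2\sqrt{1+x}} \geq \frac{e^{-100}}{2}\,k\log(1+x).
\]
Thus \eqref{eq:first} is at most $2N^{kt}(1+x)^{-c_1k^3t^2}$ for an absolute
constant $c_1 > 0$. This is less than one if $2N \leq (1+x)^{c_1k^2t}$. Hence
$\Ram(K_k[t])^2 \geq 2\Ram(K_k[t]) \geq (1+x)^{c_1k^2t}$.
\end{proof}

Since $1 + r/k \geq \sqrt r$ for $r \geq k^2$, this completes the proof of
Theorem~\ref{thm:growth}.

\section{Sparse Graphs}\label{sec:sparse}

Averaging over~\eqref{eq:classical} yields monochromatic cliques of density
$r^{-O(rk^2)}$. In Theorem~\ref{thm:nik}, the logarithm of this density would be
multiplied by $t$. The next result moves the factor $r$ from the density to the
sizes of the sets, where it is paid only once. A statement of this kind, with sets
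of relative size $r^{-100^kr^{4k^2}}$, appears in~\cite{GHW}. Our proof is modelled
on the multicolour book algorithm of Balister et al.~\cite{BBC}, with measures on
cliques in place of sets of vertices.

\begin{theorem}\label{thm:ramsey}
Let $k, r \geq 2$, $L = \log(16r)$ and $N \geq 2e^{9rkL^2}$. In every
$r$-colouring of $K_N$ there are sets $V_1, \dots, V_k$, each of size at least
$e^{-9rkL^2}N$, whose clique density in some colour is at least $e^{-6k^2L^2}$.
\end{theorem}

\begin{proof}
We maintain a set $S$ of vertices and, for each colour $i$, the following data.
\begin{itemize}
\item A list of sets $V_{i,1}, \dots, V_{i,j_i}$, and a probability measure $\nu_i$
on the cliques of colour $i$ in their product.
\item A number $p_i > 0$ with $\nu_i(N_i(y)) \geq p_i$ for all $y \in S$. Here
$N_i(y)$ is the set of tuples all of whose entries are joined to $y$ in colour $i$.
\end{itemize}
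Initially $S$ is the whole vertex set, $j_i = 0$, $\nu_i$ is the point mass on the
empty tuple, and $p_i = 1$. Each step shrinks $S$ and changes the data of a single
colour, so the data of the other colours remain valid.

Suppose that $|S| \geq 2$ and all $j_i < k$. Let $i$ be a most frequent colour in
$S$, and let $x, y \in S$ be uniform and independent. Then $xy$ has colour $i$ with
probability at least $1/(2r)$. Define
\[
  f_y = \frac{\one_{N_i(y)}}{\nu_i(N_i(y))}
  \qquad \text{and} \qquad K(x,y) = \E_{\nu_i}[f_xf_y].
\]

\emph{Extension.} Suppose that $\Prob(K < 1/2) \leq 1/(4r)$. Let $S'$ consist of
those $y$ for which at least $|S|/(8r)$ vertices $x$ are joined to $y$ in colour
$i$ and have $K(x,y) \geq 1/2$. Then $|S'| \geq |S|/(8r)$. Append $S$ to the list
of colour $i$, and set $\nu_i'(a,x) = \nu_i(a)f_x(a)/|S|$. This is a probability
measure on cliques of colour $i$. For $y \in S'$,
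\[
  \nu_i'(N_i(y))
  = \nu_i(N_i(y)) \, \E_x\big[\one_{xy \text{ has colour } i}\, K(x,y)\big]
  \geq \frac{p_i}{16r}.
\]
We replace $(S, \nu_i, p_i)$ by $(S', \nu_i', p_i/(16r))$.

\emph{Boost.} Suppose that $\Prob(K < 1/2) > 1/(4r)$. Let $m$ be the least odd
integer with $2^m \geq 8r$. Put $D = K - 1$, so that
$D(x,y) = \E_{\nu_i}[(f_x-1)(f_y-1)]$. Then
\[
  \E D^m = \big\| \E_x (f_x-1)^{\otimes m} \big\|_{L^2(\nu_i^m)}^2 \geq 0.
\]
As $m$ is odd, the positive part of $D$ satisfies
$\E D_+^m \geq 2^{-m}/(4r) \geq 2 \cdot 4^{-m}$. On the other hand,
\[
  D_+^m \leq 4^{-m} + \sum_{b \geq 0} 2^{(b-1)m}\,\one_{D \geq 2^{b-2}}.
\]
So some integer $b \geq 0$ has $\Prob(D \geq 2^{b-2}) \geq 2^{-(b+1)(m+1)}$. Put
$\lambda = 1 + 2^{b-2} \geq 5/4$, and note that $2^{b+1} \leq \lambda^4$. We can
therefore fix $x$ such that $S' = \{y \in S : K(x,y) \geq \lambda\}$ has size at
least $\lambda^{-4(m+1)}|S|$. Set $\nu_i' = f_x\nu_i$. For $y \in S'$ we have
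$\nu_i'(N_i(y)) = \nu_i(N_i(y))K(x,y) \geq \lambda p_i$. We replace
$(S, \nu_i, p_i)$ by $(S', \nu_i', \lambda p_i)$.

Now consider the steps made in a given colour $i$. There are at most $k$
extensions, so $e^{-kL} \leq p_i \leq 1$ throughout. It follows that the product
of the values of $\lambda$ over all boosts in this colour is at most $e^{kL}$.
Hence there are at most $6kL$ steps in colour $i$. Since
$m + 1 \leq \log_2(64r) \leq 2.1L$, these steps shrink $S$ by a factor of at most
\[
  (8r)^k e^{4(m+1)kL} \leq e^{9kL^2}.
\]
Thus $|S| \geq e^{-9rkL^2}N \geq 2$ at all times, and the process ends with
$j_i = k$ for some $i$.

Each step in colour $i$ multiplies the maximum density of $\nu_i$, with respect to
the uniform measure on the current product, by at most $1/p_i \leq e^{kL}$. At the
end this density is at most $e^{6k^2L^2}$. As $\nu_i$ is a probability measure on
cliques, the theorem follows.
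\end{proof}

We pass from blowups to sparse graphs by dependent random choice, followed by the
greedy embedding of Fox and Sudakov~\cite{FS}.

\begin{lemma}\label{lem:embed}
There is an absolute constant $C$ with the following property. Let $k \geq 2$,
$\Delta \geq 1$ and $\ell \geq \log 2$, and let $F$ be $k$-colourable with maximum
degree at most $\Delta$. Suppose that sets $V_1, \dots, V_k$ in a graph $\Gamma$
have clique density at least $e^{-\ell}$, and each have at least
$e^{Ck^6\ell(\Delta+\ell)}v(F)$ vertices. Then $\Gamma$ contains $F$.
\end{lemma}

\begin{proof}
Put $t = 3\Delta$, $m = \lceil \exp(6000k^5\ell(t+2\ell)) \rceil$,
$\beta = m^{-2k}$ and $\theta = \beta^2$. We choose $C$ so that
$\theta|V_i| \geq 2v(F)$ for all $i$. Let $T_i$ be a list of $t$ uniformly random
vertices of $V_i$, all choices being independent. Let $\mathcal{A}$ be the event
that any two entries of different lists are adjacent.

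We claim that $\Prob(\mathcal{A}) \geq \beta^t$. Take instead random lists of
length $m$, and join two positions when their entries are adjacent. With
probability at least $e^{-\ell}/2 \geq 1/m$, the $k$ sets of positions have clique
density at least $e^{-\ell}/2 \geq e^{-2\ell}$. They then span a $K_k[t]$, by
Theorem~\ref{thm:nik}(i). The union bound gives
$m^{kt}\Prob(\mathcal{A}) \geq 1/m$, which proves the claim.

Let $U_i$ be the set of vertices of $V_i$ adjacent to all entries of $T_j$ for all
$j \neq i$. Consider an index $i$ and a sequence $J = (j_1, \dots, j_d)$ of indices
other than $i$, where $0 \leq d \leq \Delta$. Call
$x \in V_{j_1} \times \dots \times V_{j_d}$ \emph{$i$-bad} if it lies in
$U_{j_1} \times \dots \times U_{j_d}$ and its entries have fewer than
$\theta|V_i|$ common neighbours in $U_i$. Let $b_{i,J}$ be the proportion of
$i$-bad tuples.

Fix $x$ and the lists other than $T_i$. This determines the set $Y$ of common
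neighbours of $x$ in $U_i$. If $\mathcal{A}$ holds and $x$ is $i$-bad, then
$|Y| < \theta|V_i|$ and all entries of $T_i$ lie in $Y$. Hence
$\E[\one_{\mathcal{A}}\,b_{i,J}] \leq \theta^t$. There are at most $k^{\Delta+1}$
pairs $(i,J)$, so we can fix the lists in such a way that, for all of them,
\[
  b_{i,J} \leq k^{\Delta+1}(\theta/\beta)^t \leq (k^2\beta^3)^\Delta < \xi^\Delta,
  \qquad \text{where } \xi = \frac{\theta}{2\Delta}.
\]

Fix a proper $k$-colouring of $F$ and an ordering of its vertices. We embed the
vertices in order, sending those of colour $i$ into $U_i$, and maintain the
following condition. Suppose that a vertex of colour $i$ has $d$ earlier
neighbours, of which $e$ have been embedded. Then the proportion of completions of
their images to a $d$-tuple that are $i$-bad is less than $\xi^{d-e}$. This holds
at the start.

When we reach a vertex $u$ of colour $i$, the condition says that the tuple of
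images of its earlier neighbours is not $i$-bad. So $u$ has at least $\theta|V_i|$
candidates in $U_i$. By Markov's inequality, each later neighbour of $u$ rules out
at most $\xi|V_i|$ of them. At least $\theta|V_i|/2 \geq v(F)$ candidates remain,
and one of them is unused.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We may assume that $\Delta \geq 1$. Apply Theorem~\ref{thm:ramsey}, and then
Lemma~\ref{lem:embed} with $\ell = 6k^2L^2$. We obtain a monochromatic copy of $F$
as soon as
\[
  N \geq 2\exp\big(9rkL^2 + Ck^6\ell(\Delta+\ell)\big)\,v(F).
\]
Since $L \leq 5\log r$, this gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
For the upper bound, apply Theorem~\ref{thm:sparse} to $F = H[t]$ with $k = v(H)$
and $\Delta = kt$, using $\log^2 r = O(r)$. For the lower bound, $\Ram(H[t]) > 2^r$
because $H$ is not bipartite, and $\Ram(H[t]) \geq \Ram(K_{t,t}) \geq r^{\Omega(t)}$
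for $t \geq 2$.
\end{proof}

\section{Conjectures and Open Problems}\label{sec:open}

Our results concern the order of the exponent and do not determine its constant. In
particular, they add nothing to what is known about Souza's problem of estimating
the two-colour blowup Ramsey number of $K_3$ in $K_6$. For hosts that are Ramsey
for $K_k$ but not for $K_{2k}$, we have only placed the base between
$(1+r/k)^{\Omega(k^2)}$ and $r^{O(k^7)}$.

Theorem~\ref{thm:lower} and~\eqref{eq:classical} show that $\log\Ram(K_k[t])$ is at
least of order $k(r + t\min\{k,r\})$. We believe that this is always close to the
truth.

\begin{conjecture}
For all $k \geq 3$, $r \geq 2$ and $t \geq 1$,
\[
  \log \Ram(K_k[t]) \leq k\big(r + t\min\{k,r\}\big)(\log kr)^{O(1)}.
\]
\end{conjecture}

This holds for $r \leq k$ by~\eqref{eq:classical}. We have proved it when $k$ is
bounded, when $t$ is large in terms of $k$ and $r$, and when $r \geq k^{10}$ and
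$t \leq r/k^8$.

The random colouring suggests that the exponent is governed by the degrees of $H$.
Theorem~\ref{thm:growth} shows that it is not, since $K_k$ and $K_{k-1,k-1}$ are
regular of the same degree but have exponents of order $k^2$ and $k$.

\begin{problem}
For an arbitrary graph $H$, determine
\[
  \limsup_{r \to \infty}\, \limsup_{t \to \infty}
  \frac{\log \Ram(H[t])}{t\log r}
\]
up to an absolute constant factor.
\end{problem}

\appendix
\section{Proof of Theorem~\ref{thm:nik}}\label{sec:appendix}

Fix an even integer $s \geq 4$, and let $q = s/(s-1)$. Write $\upsilon_i$ for the
uniform measure on $V_i$, and $\upsilon$ for their product. The \emph{energy} of a
family $\cH$ of cliques is
\[
  \cE(\cH) = \max\Big\{ \E_\upsilon\Big[\one_\cH(v)\prod_{i}a_i(v_i)\Big] :
  a_i \geq 0,\ \|a_i\|_{L^q(\upsilon_i)} = 1 \Big\}.
\]
It is monotone in $\cH$, and lies between the density of $\cH$ and $1$. For
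non-empty $\cH$ put $\Phi = \Phi(\cH) = -\log\cE(\cH)$. We write $\KL$ for relative
entropy.

\begin{lemma}\label{lem:weights}
If $\cH$ is non-empty, there is a probability measure $P$ on $\cH$ whose marginals
$\mu_i$, and their product $\mu$, satisfy the following.
\begin{enumerate}
\item For all $\cH' \subseteq \cH$ and all functions $u_i \geq 0$,
\[
  \E_P\Big[\one_{\cH'}\prod_i u_i(v_i)\Big]
  \leq \frac{\cE(\cH')}{\cE(\cH)}\prod_i \|u_i\|_{L^q(\mu_i)}.
\]
\item The density $\rho = P/\mu$ has $\|\rho\|_{L^s(\mu)} \leq e^\Phi$.
\item $\KL(P\|\mu) + \frac1s\sum_i \KL(\mu_i\|\upsilon_i) = \Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take maximisers $a_i$, and define $P = e^\Phi\one_\cH\prod_i a_i \cdot \upsilon$ and
$\mu_i = a_i^q\upsilon_i$. Then~(i) is the definition of $\cE(\cH')$, applied to the
functions $a_iu_i$. In particular $\E_P u(v_i) \leq \|u\|_{L^q(\mu_i)}$ for
$u \geq 0$, with equality at $u = 1$. Differentiating at $u = 1$ shows that $\mu_i$
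is the $i$th marginal of $P$.

On the support of $\mu$ we have $\rho = e^\Phi\one_\cH\prod_i a_i^{-q/s}$, because
$q - 1 = q/s$. Taking $s$th powers and integrating against $\mu$ gives~(ii). Taking
logarithms and integrating against $P$ gives~(iii).
\end{proof}

From now on, variables in $V_i$ are independent and have law $\mu_i$, unless we
write $\E_P$. Norms and inner products refer to these measures. For $i \neq j$, let
\[
  f_{ij}(x,y) = \frac{P(v_i = x,\ v_j = y)}{\mu_i(x)\mu_j(y)}.
\]
This function vanishes on non-edges and has mean one in each variable. It is a
conditional expectation of $\rho$, so $\|f_{ij}\|_s \leq e^\Phi$. By
Lemma~\ref{lem:weights}(i) and duality,
\begin{equation}\label{eq:hyper}
  \big\| \E_y f_{ij}(\cdot,y)u(y) \big\|_s \leq \|u\|_q
  \qquad \text{for all } u \geq 0.
\end{equation}
We will combine this with two cases of H\"older's inequality,
\begin{equation}\label{eq:holder}
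  \|u\|_q^s \leq \|u\|_1^{s-1}\|u\|_\infty
  \qquad \text{and} \qquad
  \|u\|_q^s \leq \|u\|_1^{s-2}\|u\|_2^2.
\end{equation}

Fix an index $w$. For $z \in V_w$, let $\cH_z$ consist of the tuples $v \in \cH$
such that $v_i$ is adjacent to $z$ for all $i \neq w$. Our aim is to bound the
average loss
\[
  \delta_w = \E_z\big[1 - \cE(\cH_z)/\cE(\cH)\big].
\]
Write $f_i = f_{iw}$ and $\zeta(z) = \prod_{i \neq w}\|f_i(\cdot,z)\|_q$, and note
that $\zeta \geq 1$. Let $0 \leq g_i \leq f_i$. By Lemma~\ref{lem:weights}(i),
\[
  1 - \frac{\cE(\cH_z)}{\cE(\cH)}
  \leq \zeta(z)\Big(1 - \frac{\cE(\cH_z)}{\cE(\cH)}\Big)
  \leq \zeta(z) - \E_P\prod_{i \neq w}g_i(v_i,z).
\]
Averaging over $z$, we obtain
\begin{equation}\label{eq:loss}
  \delta_w \leq \E\zeta - \E_P\kappa,
  \qquad \text{where } \kappa(v) = \E_z\prod_{i \neq w}g_i(v_i,z).
\end{equation}

Inequality~\eqref{eq:hyper} bounds codegrees such as $\kappa$ from above, while we
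need a bound from below. The next lemma turns one into the other. It is a form of
the decoupling and positivity argument in~\cite{KM,KLM}. We write $\bar F$ for the
mean of a function $F$.

\begin{lemma}\label{lem:reflect}
Let $F, G$ be independent random functions on a finite probability space, and let
$F', G'$ be independent copies of them. Then
\[
  \E\big(2\bar F\bar G - \langle F,G\rangle\big)^s
  \leq \big(\E\langle F,F'\rangle^s\big)^{1/2}
       \big(\E\langle G,G'\rangle^s\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The reflection $G \mapsto G^* = 2\bar G - G$ preserves inner products. The left side
equals $\E\langle F,G^*\rangle^s = \langle \E F^{\otimes s}, \E (G^*)^{\otimes s}
\rangle$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

We give two bounds on $\delta_w$, one for each part of Theorem~\ref{thm:nik}.

\begin{lemma}\label{lem:crude}
Let $\Lambda = \Phi + \log 2$. If $s \geq 2h^2\Lambda$, then
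$\delta_w \leq 23h^4\Lambda/s$.
\end{lemma}

\begin{proof}
Put $M = e^\Lambda$, $g_i = \min\{f_i, M\}$ and $\delta = 4h^2\Lambda/s$. Since
$s \geq h$, \eqref{eq:holder} and H\"older's inequality give
\begin{equation}\label{eq:zeta}
  \E\zeta \leq \prod_{i \neq w}\|f_i\|_2^{2/s} \leq M^{2h/s}
  \leq 1 + 4h\Lambda/s.
\end{equation}

We first claim that, for any indices $i_1, \dots, i_m \neq w$, possibly repeated,
and independent $x_l \in V_{i_l}$,
\begin{equation}\label{eq:tail}
  \E_{x_1,\dots,x_m}\Big(\E_z\prod_{l \leq m}g_{i_l}(x_l,z)\Big)^s
  \leq M^{\binom m2}.
\end{equation}
This is clear for $m = 1$. For $m > 1$, fix $x_1, \dots, x_{m-1}$ and let
$u = \prod_{l < m}g_{i_l}(x_l,\cdot)$. By~\eqref{eq:hyper} and~\eqref{eq:holder},
the expectation over $x_m$ is at most $\|u\|_1^{s-1}M^{m-1}$. The claim follows by
Jensen's inequality and induction.

For a non-empty set $A$ of indices other than $w$, define
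\[
  \kappa_A(v) = \E_z\prod_{i \in A}g_i(v_i,z)
  \qquad \text{and} \qquad \eta_A = \E_P(1 - \kappa_A)_+.
\]
For a single index we have
$\eta_{\{i\}} = \E(f_i - g_i) \leq M^{1-s}\E f_i^s \leq M2^{-s} \leq \delta$.

Now let $A$ and $B$ be disjoint, and put
$X = \max\{1, |2\kappa_A\kappa_B - \kappa_{A \cup B}|\}$. Apply
Lemma~\ref{lem:reflect} to $\prod_{i \in A}g_i(v_i,\cdot)$ and
$\prod_{i \in B}g_i(v_i,\cdot)$. As $s$ is even, \eqref{eq:tail} gives
$\E X^s \leq 1 + M^{|A|^2+|B|^2} \leq 2M^{h^2}$. Therefore
\[
  \E_P X^{s/2} \leq \|\rho\|_2\,(\E X^s)^{1/2} \leq M^{h^2},
  \qquad \text{and so} \qquad
  \E_P X \leq M^{2h^2/s} \leq 1 + \delta.
\]
We also have $\kappa_{A \cup B} \geq 2\kappa_A\kappa_B - X$ and
$\kappa_A\kappa_B \geq 1 - (1-\kappa_A)_+ - (1-\kappa_B)_+$. Hence
\[
  \eta_{A \cup B} \leq 2\eta_A + 2\eta_B + \delta.
\]
By induction on $j$, we get $\eta_A + \delta/3 \leq 4^{j+1}\delta/3$ whenever
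$|A| \leq 2^j$. Thus $1 - \E_P\kappa \leq 16h^2\delta/3 \leq 22h^4\Lambda/s$.
Together with~\eqref{eq:loss} and~\eqref{eq:zeta}, this proves the lemma.
\end{proof}

For the second bound, let $I_{ij} = \E[f_{ij}\log f_{ij}] \geq 0$ be the mutual
information of $v_i$ and $v_j$ under $P$. Put $I_w = \sum_{i \neq w}I_{iw}$ and
$I = \sum_{i<j}I_{ij}$.

\begin{lemma}\label{lem:sharp}
We have $I \leq 2\Phi$. Moreover, if $s \geq 2h + 2$, then
\[
  \delta_w \leq \frac{I + hI_w}{s} + O(s^{-3/2}),
\]
where the implied constant depends only on $h$ and an upper bound for $\Phi$.
\end{lemma}

\begin{proof}
Fix $j$ and $y \in V_j$. The functions $u_i = f_{ij}(\cdot,y)^{1/q}$ have
$\|u_i\|_q = 1$, so $\E_P\prod_{i<j}u_i(v_i) \leq 1$ by
Lemma~\ref{lem:weights}(i). Let $Q$ be the law of $(v_1, \dots, v_{j-1})$ under
$P$, and let $Q_y$ be its law given $v_j = y$. By Jensen's inequality,
$\KL(Q_y\|Q) \geq \E_{Q_y}\sum_{i<j}\log u_i(v_i)$. Averaging over $y$ and summing
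over $j$, the chain rule gives $\KL(P\|\mu) \geq I/q$. Hence $I \leq 2\Phi$ by
Lemma~\ref{lem:weights}(iii).

By Taylor's theorem, $y^q \leq y + (q-1)y\log y + O\big((q-1)^2(1+y^2)\big)$ for
$y \geq 0$. So a random variable $Y \geq 0$ with $\E Y = 1$ and $\E Y^2 = O(1)$
satisfies
\begin{equation}\label{eq:taylor}
  \|Y\|_q \leq \E Y^q \leq 1 + \frac{\E[Y\log Y]}{s} + O(s^{-2}).
\end{equation}
We apply this to products of at most $h+1$ of the functions $f_{ij}$, which have
bounded second moments by H\"older's inequality. With
$Y = \prod_{i \neq w}f_i(v_i,z)$ we get
\begin{equation}\label{eq:zeta2}
  \E\zeta \leq \E\zeta^q = \E Y^q \leq 1 + I_w/s + O(s^{-2}).
\end{equation}

Take $g_i = f_i$ in~\eqref{eq:loss}. Since each $f_i$ has mean one in $z$,
\[
  \kappa = 1 + \sum_{|S| \geq 2}\xi_S,
  \qquad \text{where } \xi_S(v) = \E_z\prod_{i \in S}\big(f_i(v_i,z) - 1\big)
\]
and $S$ ranges over sets of indices other than $w$.

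Suppose first that $|S| \geq 3$. Put
$D_i(z,z') = \langle f_i(\cdot,z) - 1, f_i(\cdot,z') - 1\rangle$, so that
$\E\xi_S^2 = \E\prod_{i \in S}D_i(z,z')$. By~\eqref{eq:hyper}
and~\eqref{eq:holder}, $\E_{z'}(1 + D_i(z,z'))^s \leq \|f_i(\cdot,z)\|_2^2$, and
hence $\E(1+D_i)^s \leq e^{2\Phi}$. Every moment
$\E D_i^m = \|\E_z(f_i(\cdot,z)-1)^{\otimes m}\|_2^2$ is non-negative. The binomial
theorem now gives $\binom{s}{2h}\E D_i^{2h} \leq e^{2\Phi}$, that is,
$\|D_i\|_{2h} = O(1/s)$. By H\"older's inequality $\E\xi_S^2 = O(s^{-3})$, and so
\begin{equation}\label{eq:higher}
  |\E_P\xi_S| \leq \|\rho\|_2\|\xi_S\|_2 = O(s^{-3/2}).
\end{equation}

Now suppose that $S = \{i,j\}$. Put $\alpha(x) = \|f_i(x,\cdot)\|_q$ and
$\beta(y) = \|f_j(y,\cdot)\|_q$, both at least one. Consider the random functions
$F = f_i(x,\cdot)/\alpha(x)$ and $G = f_j(y,\cdot)/\beta(y)$. We have
$\langle F,F'\rangle \leq \langle F, f_i(x',\cdot)\rangle$ and $\|F\|_q = 1$, so
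$\E\langle F,F'\rangle^s \leq 1$ by~\eqref{eq:hyper}. The same holds for $G$. Since
\[
  2\bar F\bar G - \langle F,G\rangle = \frac{1 - \xi_S(x,y)}{\alpha(x)\beta(y)},
\]
Lemma~\ref{lem:reflect} shows that this function has $L^s$ norm at most one. By
H\"older's inequality,
\[
  1 - \E_P\xi_S = \E\big[f_{ij}(1 - \xi_S)\big]
  \leq \|f_{ij}\alpha\beta\|_q = \|Y\|_q,
\]
where $Y = f_{ij}(x,y)f_i(x,z)f_j(y,z')$. Here $\E Y = 1$ and
$\E[Y\log Y] = I_{ij} + I_{iw} + I_{jw}$. So~\eqref{eq:taylor} gives
\[
  -\E_P\xi_S \leq (I_{ij} + I_{iw} + I_{jw})/s + O(s^{-2}).
\]
Summing over pairs and using~\eqref{eq:higher}, we get
$1 - \E_P\kappa \leq (I + (h-2)I_w)/s + O(s^{-3/2})$. The lemma follows
from~\eqref{eq:loss} and~\eqref{eq:zeta2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nik}]
We grow sets $T_i \subseteq V_i$ of size at most $t$, any two of which are
completely joined. We also keep a family $\cH$ of cliques with
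$\Phi(\cH) \leq 2\ell$, such that for each $v \in \cH$ and $i \neq j$ the entry
$v_i$ is adjacent to all of $T_j$. At the start the $T_i$ are empty and $\cH$ is
the family of all cliques, so that $\Phi(\cH) \leq \ell$.

In a step, we apply Lemma~\ref{lem:weights} to $\cH$ and choose an index $w$ with
$|T_w| < t$ such that
\begin{equation}\label{eq:step}
  \delta_w \leq \delta \leq \tfrac14
  \qquad \text{and} \qquad
  2\KL(\mu_w\|\upsilon_w) + 2\log 2 < \log(n/t),
\end{equation}
where $\delta$ is specified below. By Markov's inequality, a set of vertices $z$ of
$\mu_w$-measure at least $1/2$ has
$\cE(\cH_z) \geq (1-2\delta)\cE(\cH) \geq e^{-4\delta}\cE(\cH)$. The standard
inequality $\KL(\mu_w\|\upsilon_w) \geq \mu_w(T_w)\log(n/t) - \log 2$ shows that
$\mu_w(T_w) < 1/2$. So we can pick such a vertex $z \notin T_w$ in the support of
$\mu_w$. It is the $w$th entry of a member of $\cH$, and is therefore adjacent to
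all of $T_j$ for $j \neq w$. We add $z$ to $T_w$ and replace $\cH$ by $\cH_z$.

There are at most $ht$ steps, and each raises $\Phi$ by at most $4\delta$. It
remains to choose $s$, $\delta$ and $w$ so that $4ht\delta \leq \ell$
and~\eqref{eq:step} holds.

For~(i), take $s = 300h^5\lceil t+\ell\rceil$ and $\delta = 69h^4\ell/s$, and let
$w$ be any index with $|T_w| < t$. Then $\delta \leq 1/4$ and
$4ht\delta \leq \ell$. Since $\Lambda \leq 3\ell$, Lemma~\ref{lem:crude} gives
$\delta_w \leq \delta$. By Lemma~\ref{lem:weights}(iii) we have
$\KL(\mu_w\|\upsilon_w) \leq 2\ell s$, while $\log n \geq 5\ell s$.
So~\eqref{eq:step} holds, and we can continue until every $T_i$ has size $t$.

For~(ii), take $s = 200kt$ and $\delta = 25\ell/s$. Then $4ht\delta = \ell$, and
$\delta \leq 1/4$ for large $t$. We stop as soon as $k$ of the sets $T_i$ have size
$t$. Until then, more than $k$ indices are available. By
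Lemmas~\ref{lem:weights}(iii) and~\ref{lem:sharp},
\[
  \sum_w \Big(I_w + \frac1s\KL(\mu_w\|\upsilon_w)\Big) \leq 2I + \Phi \leq 10\ell,
\]
so some available $w$ contributes at most $10\ell/k$ to this sum. For this $w$,
Lemma~\ref{lem:sharp} gives $\delta_w \leq 24\ell/s + O(s^{-3/2}) \leq \delta$ when
$t$ is large. Also $\KL(\mu_w\|\upsilon_w) \leq 10\ell s/k = 2000\,\ell t$, while
$\log n \geq 5000\,\ell t$. So~\eqref{eq:step} holds, and the $k$ completed sets
form the required copy of $K_k[t]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} Y.~Attwa, A.~L\'opez Vidal and P.~Morris, \emph{A note on multicolour
Ramsey numbers and random sphere graphs}, arXiv:2602.02155.

\bibitem{BBC} P.~Balister, B.~Bollob\'as, M.~Campos, S.~Griffiths, E.~Hurley,
R.~Morris, J.~Sahasrabudhe and M.~Tiba, \emph{Upper bounds for multicolour Ramsey
numbers}, J. Amer. Math. Soc. \textbf{39} (2026), 765--780.

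\bibitem{CP} M.~Campos and C.~Pohoata, \emph{An update on multicolor Ramsey lower
bounds}, arXiv:2601.15183.

\bibitem{DSz} K.R.~Davidson and S.J.~Szarek, \emph{Local operator theory, random
matrices and Banach spaces}, Handbook of the Geometry of Banach Spaces, Vol.~I,
North-Holland, 2001, 317--366.

\bibitem{DS} N.~Dragani\'c and B.~Sudakov, \emph{Ramsey numbers of sparse graphs:
the power of many cliques}, arXiv:2612.02430.

\bibitem{Erdos} P.~Erd\H{o}s, \emph{Some remarks on the theory of graphs}, Bull.
Amer. Math. Soc. \textbf{53} (1947), 292--294.

\bibitem{ES} P.~Erd\H{o}s and G.~Szekeres, \emph{A combinatorial problem in
geometry}, Compositio Math. \textbf{2} (1935), 463--470.

\bibitem{FHHK} Y.~Filmus, H.~Hatami, K.~Hosseini and E.~Kelman, \emph{Sparse graph
counting and Kelley--Meka bounds for binary systems}, Proceedings of FOCS 2024.

\bibitem{FLW} J.~Fox, S.~Luo and Y.~Wigderson, \emph{Extremal and Ramsey results on
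graph blowups}, J. Comb. \textbf{12} (2021), 1--15; arXiv:1912.08328.

\bibitem{FS} J.~Fox and B.~Sudakov, \emph{Density theorems for bipartite graphs and
related Ramsey-type results}, Combinatorica \textbf{29} (2009), 153--196.

\bibitem{FWZ} J.~Fox, Y.~Wigderson and Y.~Zhou, \emph{Finding blowups one vertex at
a time}, arXiv:2605.23301.

\bibitem{GH} A.~Gir\~ao and R.~Hancock, \emph{Two Ramsey problems in blowups of
graphs}, European J. Combin. \textbf{120} (2024).

\bibitem{GHW} A.~Gir\~ao, Z.~Hunter and Y.~Wigderson, \emph{Blowups of
triangle-free graphs}, Adv. Comb. (2025), Paper No.~10.

\bibitem{HMS} Z.~Hunter, A.~Milojevi\'c and B.~Sudakov, \emph{Gaussian random
graphs and Ramsey numbers}, arXiv:2512.17718.

\bibitem{KLM} Z.~Kelley, S.~Lovett and R.~Meka, \emph{Explicit separations between
randomized and deterministic Number-on-Forehead communication}, Proceedings of
STOC 2024.

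\bibitem{KM} Z.~Kelley and R.~Meka, \emph{Strong bounds for 3-progressions},
Proceedings of FOCS 2023.

\bibitem{Lefmann} H.~Lefmann, \emph{A note on Ramsey numbers}, Studia Sci. Math.
Hungar. \textbf{22} (1987), 445--446.

\bibitem{MSX} J.~Ma, W.~Shen and S.~Xie, \emph{An exponential improvement for
Ramsey lower bounds}, arXiv:2507.12926.

\bibitem{Nik} V.~Nikiforov, \emph{Graphs with many $r$-cliques have large complete
$r$-partite subgraphs}, Bull. Lond. Math. Soc. \textbf{40} (2008), 23--25.

\bibitem{Sawin} W.~Sawin, \emph{An improved lower bound for multicolor Ramsey
numbers and a problem of Erd\H{o}s}, J. Combin. Theory Ser. A \textbf{188} (2022).

\bibitem{Souza} V.~Souza, \emph{Blowup Ramsey numbers}, European J. Combin.
\textbf{92} (2021).

\end{thebibliography}

\end{document}
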